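# On Positive Ricci Curvature and Parallelizable Handlebodies

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that the boundary of a parallelizable plumbing with simply connected strata has a metric of positive Ricci curvature. Many sheets of the plumbing may pass through one point, and nothing is assumed about their curvature. We deduce that for every $\delta>0$ and all large $n$, the boundary of a simply connected parallelizable $(n+1)$-manifold with handles of index at most $(1-\delta)n$ has positive Ricci curvature. In particular, every closed $\delta n$-connected stably parallelizable $n$-manifold is homeomorphic to a manifold of positive Ricci curvature.

## Introduction

Let $W$ be a compact $(n+1)$-manifold built from handles of index at most $n-2$. Then $\partial W$ has a metric of positive scalar curvature. This follows from the surgery theorem of Gromov–Lawson [GL] and Schoen–Yau [ScY]; see also Carr [Ca]. It is an old question whether, for simply connected manifolds, positive Ricci curvature is any more restrictive.

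Sha and Yang [SY] found Ricci positive metrics on connected sums of products of two spheres. Boyer, Galicki and Nakamaye [BGN1] recovered the five-dimensional case from positive Sasakian geometry. Plumbing and Sasakian geometry also give such metrics on the homotopy spheres that bound parallelizable manifolds [Wr, BGN2], and on large classes of manifolds whose homology lies in the middle dimensions [BG, CW]. Burdick [Bu] and Reiser [Re1, Re2] treat connected sums and tree-like plumbings of bundles over Ricci positive bases. Each of these constructions starts from an explicit description of the manifold.

Here we consider plumbings general enough to describe an arbitrary handlebody. An *arrangement* in $W$ is a finite family of closed submanifolds of the interior, in general position and with trivialized normal bundles. For $J\subset\{1,\dots,r\}$ we write $A_J=\bigcap_{j\in J}A_j$, with $A_\emptyset=W$. A *spine* is a polyhedron in the interior of $W$ whose inclusion is a homotopy equivalence.

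**Theorem A:** *Let $W^{n+1}$ be compact and parallelizable, with $W$ and $\partial W$ simply connected. Let $K$ be a spine. Let $A_1,\dots,A_r,B_1,\dots,B_s$, $r\ge2$, be an arrangement in which the $A_j$ have codimension $101$ and the $B_i$ codimension $6$. Suppose that*

1. *$K$ lies both in $\bigcup A_j$ and in $\bigcup B_i$;*
2. *every $K\cap A_J$ is nonempty, connected and simply connected;*
3. *$\dim K\le n-101r-6$.*

*Then $\partial W$ admits a metric of positive Ricci curvature.*

The two codimensions are chosen for convenience. By constructing such arrangements we obtain our main result.

**Theorem B:** *For every $\delta>0$ there is an $n_0$ with the following property. Let $n\ge n_0$, and let $W^{n+1}$ be a compact simply connected parallelizable manifold built from handles of index at most $(1-\delta)n$. Then $\partial W$ admits a metric of positive Ricci curvature.*

The number of handles and their attaching maps are unrestricted, and the indices go far above the middle dimension. For example, $W$ can be a regular neighborhood of any simply connected polyhedron of dimension at most $(1-\delta)n$ in $\mathbb R^{n+1}$.

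**Corollary C:** *Let $\delta>0$, let $n$ be large in terms of $\delta$, and let $M^n$ be closed, $\delta n$-connected and stably parallelizable. Then $M\#\Sigma$ admits a metric of positive Ricci curvature for some homotopy sphere $\Sigma$. If $M$ bounds a parallelizable manifold, for instance if it is a hypersurface in $\mathbb R^{n+1}$, then $M$ itself admits one.*

The closest earlier result is that of Crowley and Wraith [CW], which has the same form for $(2k-2)$-connected $(4k-1)$-manifolds. It rests on a classification of those manifolds. We use no classification, and as $\delta\to0$ our manifolds may carry cup products and Massey products of any length.

The proof passes through weighted manifolds, whose relation to warped products is explained in [Lo]. Surgery for weighted Ricci curvature is studied in [RT], and for spectral curvature conditions in [BD, AX]. Weighted positivity alone does not imply Ricci positivity [Li], and the submanifolds $A_j$ supply the spheres that absorb the weight. We borrow several ideas:

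- slow variation of cones, from Colding and Naber [CN];
- paying for a local change of topology with a small sphere fibre, from [SY] and from Hupp, Naber and Wang [HNW];
- conformal change by a supersolution, as in Shen and Ye [ShY];
- collapsing spheres over the faces of a manifold with corners, from Davis and Januszkiewicz [DJ].

Polyhedra are subcomplexes of smooth triangulations compatible with the submanifolds at hand. Regular neighborhoods are smooth and transverse to these submanifolds, and corners are rounded.

## 1. Some Weighted Manifolds with Little Negative Curvature

For a metric $g$ and a function $f$ put
$$\mathrm{Ric}^Q_f=\mathrm{Ric}+\mathrm{Hess}f-\tfrac1Q\,df^2,\qquad \Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle .$$
Integrals are taken with the weight $e^{-f}$. Suppose that $g=g_P+\sum w_i^2g_{S^{p_i}}$, where $f$ and the $w_i$ are functions on $P$, and put $F=f-\sum p_i\log w_i$. Then $\mathrm{Ric}^Q_f$ has no mixed terms. On $P$, and on a unit vector tangent to the $i$-th sphere, it equals respectively
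$$\mathrm{Ric}^Q_f(g_P)-\sum_i p_i\frac{\mathrm{Hess}\,w_i}{w_i},\qquad\qquad \frac{p_i-1}{w_i^2}-\Delta_F\log w_i. \tag{1.1}$$

A *slow profile* is a function $\omega(x)=xe^{a(x)}$ with $a\le0$ and $|xa'|+|x^2a''|\le\eta$, where $\eta$ is small. The cone $dx^2+\omega^2g_{S^p}$ then has $\mathrm{Ric}\ge-C\eta/x^2$. Given enough room in $\log x$, the ratio $\omega/x$ can pass between any two values in $(0,1]$.

Fix $q=100$. Let $\Gamma$ be $\mathbb R^{q+1}$ with a metric $dt^2+R(t)^2g_{S^q}$, $t\ge-4$. We take $R$ concave, $R=1$ for $t\ge0$, and the Ricci curvature positive for $t<0$. Our model space is
$$N=\Gamma^r\times S^d,\qquad d=n+1-101r\ge7 .$$
Choose $c_0>0$ with $\mathrm{Ric}\ge c_0$ on $S^d$, on the part $t\le-\frac12$ of $\Gamma$, and in the spherical directions of $\Gamma$.

A *cylindrical manifold* is an $(n+1)$-manifold $X$, possibly with boundary, whose ends look like those of $N$. That is, it has a proper map $(t_1,\dots,t_r):X\to[-4,\infty)^r$ and compatible identifications
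$$\{t_j\ge-3\text{ for }j\in J\}=X_J\times\prod_{j\in J}\{t\ge-3\}\subset X_J\times\Gamma^J .$$
Adding the points $t_j=\infty$ gives a compact manifold $\bar X$ with strata $\bar X_J$. All metrics, functions and submanifolds in this section are products on these regions, with the metric of $\Gamma$ on the factors $\{t\ge-3\}$. So all bounds are as on a compact manifold. Only test functions are exempt from this rule.

**Definition 1.2:** *A weighted cylindrical manifold $(X,g,f)$ is **$\varepsilon$-small** if there are functions $V\ge0$ and $0\le\zeta\le1$ on $X$, and $V'\ge1$ on $\partial X$, with the following properties.*

*(a) $\mathrm{Ric}^4_f\ge(c_0-V)g$ on vectors orthogonal to those $\partial/\partial t_j$ for which $t_j\ge-\frac12$. The second fundamental form of the boundary satisfies $\mathrm{II}\ge-V'$.*

*(b) The support of $\zeta$ lies in an interior region where $f=0$. This region is identified isometrically with a region of $N$, preserving the $t_j$, and $\zeta$ extends by zero to a Lipschitz function on $N$. Moreover $|\nabla\zeta|^2+1-\zeta^2\le V$.*

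*(c) For all compactly supported $\phi$,*
$$\int_XV\phi^2+\int_{\partial X}V'\phi^2\le\varepsilon\int_X(|\nabla\phi|^2+\phi^2).$$

Thus $N$ is $0$-small. We shall modify it near sets of codimension at least three. The errors are controlled by a Hardy inequality
$$\int_X\frac{\phi^2}{\rho^2}+\int_{\partial X}\frac{\phi^2}{\rho}\le C_H\int_X(|\nabla\phi|^2+\phi^2). \tag{1.3}$$
The interior part of 1.3 follows by integrating $\mathrm{div}_f(\phi^2E)$ whenever there is a vector field $E$ with
$$|E|\le C/\rho,\qquad \mathrm{div}_fE\ge c/\rho^2-C,$$
that does not point outward along $\partial X$. We call such an $E$ a *Hardy field*.

**Lemma 1.4:** *Let $X$ be $\varepsilon$-small and let $\varepsilon'>\varepsilon$. Suppose that $X$ is changed, and that on the new manifold there is a Lipschitz function $\rho$ such that*

- *1.3 holds;*
- *$\mathrm{Ric}^4_f\ge-\eta\rho^{-2}$ and $\mathrm{II}\ge-\eta\rho^{-1}$ on $\{\rho\le\tau\}$;*
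- *nothing has been changed outside $\{\rho\le\tau'\}$.*

*If $\eta C_H$, $\tau$ and $\tau'/\tau$ are small enough, then the new manifold is $\varepsilon'$-small.*

**Proof:** Take a logarithmic cutoff $\xi$, equal to $0$ for $\rho\le\tau'$ and to $1$ for $\rho\ge\tau$, with $|\nabla\xi|^2\le\eta\rho^{-2}$. Fix a small $\nu>0$, and replace $\zeta$, $V$, $V'$ by
$$\xi\zeta,\qquad(1+\nu)\xi^2V+C_\nu\eta\rho^{-2}1_{\rho\le\tau},\qquad \xi^2V'+2\eta\rho^{-1}1_{\rho\le\tau}.$$
For small $\tau$, (a) and (b) hold. Apply the old inequality (c) to $\xi\phi$, and 1.3 to the remaining terms. This gives (c) with the constant $(1+\nu)^2\varepsilon+C'_\nu\eta C_H$. ∎

When the new metric is smooth, $V$ and $V'$ can be taken bounded and smooth. Since $\varepsilon'$ is arbitrary, the lemma can be used any finite number of times.

**Lemma 1.5:** *Let $Z$ be a neat immersed submanifold of an $\varepsilon$-small $X$, framed, of codimension $k\ge3$ and with normal crossings. After an arbitrarily small increase of $\varepsilon$, we may assume the following. Near each $i$-fold stratum of $Z$, the metric is locally the product of the stratum with the Euclidean normal spaces $(\mathbb R^k)^i$, and $f$ is constant on these spaces.*

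**Proof:** Choose compatible tubular neighborhoods and any pair $(g',f')$ of this form. Let $\rho$ be the distance to $Z$. Interpolate between $(g,f)$ and $(g',f')$ by a product of logarithmic cutoffs, with first derivatives at most $\eta/\rho$ and second derivatives at most $\eta/\rho^2$. Then $\mathrm{Ric}^4_f\ge-C-C\eta\rho^{-2}$ and $\mathrm{II}\ge-C-C\eta\rho^{-1}$.

These metrics are uniformly equivalent to $g$. So the interior part of 1.3 is the classical Hardy inequality for each branch. The boundary part follows by integrating along collar lines of length $\rho$. Now apply Lemma 1.4. ∎

**Lemma 1.6:** *Let $Z$ be a neat embedded framed submanifold of codimension $k\ge3$ in an $\varepsilon$-small $X$. Then the complement of a tubular neighborhood of $Z$ has an $\varepsilon'$-small structure for every $\varepsilon'>\varepsilon$.*

**Proof:** By Lemma 1.5 the metric near $Z$ is $g_Z+dx^2+x^2g_{S^{k-1}}$. Replace $x^2$ by $\omega(x)^2$, where $\omega$ is a slow profile equal to $x$ outside a small neighborhood of $0$. For a small $\sigma$ we can arrange that $\omega\le\eta x$ for $x\le5\sigma$. Put $\rho=x-\sigma$. Let $\Phi$ be concave, with $\Phi(y)=y/3$ for $y\le2$ and $\Phi(y)=1$ for $y\ge4$. Replace $f$ by $f-2\log\Phi(\rho/\sigma)$, and remove the set $\rho<\eta\sigma$.

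In the radial direction the new weight contributes $-2\Phi_{\rho\rho}/\Phi+(\Phi_\rho/\Phi)^2$. This absorbs its cross term with the old $df$, up to a bounded error. In the spherical directions, for $x\le5\sigma$, formula 1.1 gives at least
$$\frac1{\eta^2x^2}-\frac C{x\rho}\ge-\frac{C^2\eta^2}{\rho^2}.$$
So $\mathrm{Ric}^4_f\ge-C-C\eta\rho^{-2}$. On the new boundary, $\mathrm{II}\ge-C/\sigma=-C\eta/\rho$.

The radial logarithmic derivative of the density $\Phi^2\omega^{k-1}$ is at least $1.2/\rho$. This comes from $\Phi$ for $\rho\le2\sigma$, and from $\omega$ for $\rho\ge2\sigma$. Hence $\rho^{-1}\partial_x$, cut off at a fixed radius, is a Hardy field. Its flux gives the term of 1.3 on the new boundary, and the old boundary is treated as in Lemma 1.5.

The corner is convex. Rounding it keeps $\mathrm{II}$ bounded below, on a set of arbitrarily small area. Now apply Lemma 1.4. ∎

Next we smooth metrics with edges. Let $Q$ be a manifold with corners whose faces have transverse defining functions $x_i$. Let $g_Q$ and $f$ be smooth up to the corners. Let $p\ge2$, and let $\omega$ be a slow profile equal to $\delta_1x$ near $0$. Consider
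$$g_Q+\sum_i\omega(x_i)^2g_{S^p}$$
on the manifold obtained by collapsing the $i$-th sphere over the face $x_i=0$. Its smooth structure is defined by a system of collars, and is unique up to diffeomorphism. This description need only be local: a sphere may be counted as part of $Q$ in a region where $\omega(x_i)=x_i$. Put $\rho=\min x_i$.

**Lemma 1.7:** *For every $\eta>0$, the metric and weight can be made smooth by a change in an arbitrarily small neighborhood of $\{\rho=0\}$. Near the $i$-th face they become a product with Euclidean $\mathbb R^{p+1}$, with radial coordinate $x_i$. Inequality 1.3 holds. For small $\rho$,*

- *$\mathrm{Ric}^4_f\ge-\eta\rho^{-2}$ on $Q$;*
- *$\mathrm{Ric}^4_f\ge-(\eta+C_1\delta_1^2)\rho^{-2}$ on the spheres.*

*The constants $C_1$ and $C_H$ depend neither on $\eta$ nor on $\omega$.*

**Proof:** Choose compatible collars with coordinates $x_i$. Choose data $g'_Q$, $f'$, $x'_l$ that are products on these collars, with $x'_l=x_l$ near $x_l=0$. Interpolate as in Lemma 1.5, with a parameter $\eta'$. The resulting metrics on $Q$ are uniformly equivalent and have curvature $O(1+\eta'\rho^{-2})$. The interpolated functions $x_l$ have bounded gradient and Hessian $O(1+\eta'/\rho)$.

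By 1.1 the error on $Q$ is $O(\rho^{-1}+\eta'\rho^{-2})$. On the $l$-th sphere there is also the term
$$\frac{p-1}{\omega(x_l)^2}-\frac C{x_l\,\rho}.$$
Where $\omega(x_l)=\delta_1x_l$, this is at least $-C^2\delta_1^2\rho^{-2}$. Elsewhere $x_l$ is bounded below, and the term is at least $-O(\rho^{-1})$. Terms of order $\rho^{-1}$ are harmless for small $\rho$.

Still closer to the faces the metric is an exact product. There we continue $\omega$ by a slow profile that equals $x$ near $0$.

Let $\beta$ be a fixed cutoff supported in the collars. Then
$$E=\Big(\sum_i\frac{\beta(x_i)}{x_i}\Big)\sum_l\beta(x_l)\frac{\partial}{\partial x_l}$$
is a Hardy field, because the logarithmic derivative of $\omega^p$ is at least $3/(2x)$. ∎

We now turn an immersion into an embedding by changing the target.

**Proposition 1.8:** *Let $\iota:O\to N$ be an immersion of codimension zero. Let $B\subset O$ be the union of an arrangement of codimension $6$. Assume that everything is a product on the ends, that $B$ is compact apart from the ends, and that $\iota$ immerses the members of $B$ with normal crossings. Then for every $\varepsilon>0$, a neighborhood of $B$ in $O$ embeds, as a product on the ends, in an $\varepsilon$-small manifold $N'$ without boundary whose strata $\bar N'_J$ are all $2$-connected.*

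**Proof:** Apply Lemma 1.5 to $\iota(B)$. Near each point there are finitely many branches. Each has a distance function $\rho_i$, a normal sphere $S^5$, and a lift of its tube to $O$. Call two branches *foreign* if their lifts differ.

Let $\mathrm{smin}$ be a regularized minimum of width $\sigma/100$. It is smooth, symmetric, concave and nondecreasing, and it commutes with adding a constant. It lies within $\sigma/100$ below the minimum, and it ignores arguments that exceed the minimum by $\sigma/100$. Put
$$x_i=\mathrm{smin}\big(\rho_i,\ \ 2\rho_i+4\rho_l-4\sigma+e_i\ :\ l\text{ foreign to }i\big).$$
Here $e_i$ is a generic function on the tube of the branch, invariant under the normal rotations of all branches present, and as small as we like in $C^2$. We have $x_i=\rho_i$ unless $\rho_i+4\rho_l\le5\sigma$ for some foreign $l$. Define $N'$ by keeping the region where all $x_i\ge0$, and collapsing the $i$-th sphere where $x_i=0$.

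*Topology.* Suppose that $\rho_i\le\sigma/10$ at a point of this region. For each foreign $l$, the inequality $x_l\ge0$ gives $\rho_l\ge1.7\sigma$. It follows that $x_{i'}=\rho_{i'}$ for every branch $i'$ not foreign to $i$, including $i$ itself. At every other zero of $x_i$ the first argument of $\mathrm{smin}$ is ignored. So by Sard's theorem, generic $e_i$ make the faces transverse.

On the set $\rho_i\le\sigma/10$, a foreign $x_l$ depends, apart from $e_l$, only on $\rho_l$ and on the distances to branches not foreign to $i$. It increases strictly with $\rho_l$, and equals $\rho_l$ when $\rho_l$ is large. Replace each foreign $\rho_l$ by $x_l$, and then use the lift belonging to $i$. This identifies the part of $N'$ where some $\rho_i<\sigma/10$ with a neighborhood of $B$ in $O$.

Let $E_0=\sum\beta(\rho_i)\,\partial/\partial\rho_i$, with $\beta$ a fixed cutoff. Near the branches, $\frac12\le E_0x_i\le7$. The flow of $E_0$ therefore shows that $\{x_i>0\text{ for all }i\}$ is homotopy equivalent to $N\setminus\iota(B)$, and likewise in each stratum. The strata of $\bar N$ are $2$-connected. Removing or inserting sets of codimension $6$ does not change this.

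*Curvature.* Keep the metric orthogonal to the spheres, and give the $i$-th sphere the radius $\omega(x_i)$. Here $\omega$ is a slow profile with

- $\omega=x$ outside a small neighborhood of $0$;
- $\omega\le\eta x$ for $x\le10\sigma$;
- $\omega=\delta_1x$ near $0$.

Put $\rho=\min x_i$. Up to the $e_i$, the functions $x_i$ are concave and have uniformly bounded gradients. So 1.1 gives the lower bound $-C-C\eta\rho^{-2}$ orthogonally to the spheres, and on the spheres with $\rho_i\ge10\sigma$. On the remaining spheres it gives
$$\frac4{\eta^2x_i^2}-\frac C{x_i\rho}\ge-\frac{C^2\eta^2}{\rho^2}.$$
The field $\big(\sum\beta(\rho_i)/x_i\big)E_0$ is a Hardy field, with constants independent of $\sigma$, $e_i$ and $\omega$. By Lemma 1.4 this metric with edges is $\varepsilon/2$-small.

Finally, choose $\delta_1$ small compared with the constants of Lemma 1.7. Then smooth the edges by that lemma and use Lemma 1.4 again. ∎

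## 2. Positive Ricci Curvature on Plumbings

We use two standard theorems.

- The Smale–Hirsch theorem [EM]. Near a polyhedron of positive codimension, a fibrewise isomorphism of tangent bundles is homotopic to the derivative of an immersion. This also holds relative to a region where it already is one.
- Smale's theorem [Sm]. A compact manifold of dimension at least six, which is simply connected and has simply connected boundary, has a handle decomposition with only the handles required by its homology.

**Lemma 2.1:** *Let $A_1,\dots,A_r$ be an arrangement of codimension $c$ in a parallelized $W^{n+1}$, and let $K$ be a polyhedron of dimension at most $n-cr-2$. Then a neighborhood of $K$ has*

1. *an immersion into $(S^c)^r\times\mathbb R^{n+1-cr}$ for which $A_j$ is the preimage of $\infty$ under the $j$-th component;*
2. *an immersion into $(\mathbb R^c)^r\times\mathbb R^{n+1-cr}$ whose $j$-th component vanishes on $A_j$, and whose derivative is homotopic to the parallelization.*

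**Proof:** Let $T$ be $S^c$ or $\mathbb R^c$. In the first case let $\psi_j:W\to T$ be the Pontryagin–Thom map of $A_j$. In the second case let it be any extension of the normal coordinates.

Over $K$ there is an epimorphism $TW\to\bigoplus\psi_j^*TT$ whose $j$-th component is $d\psi_j$ along $A_j$. Indeed, the obstructions lie in homotopy groups of $(n-cr)$-connected Stiefel manifolds. The kernel is stably trivial and has rank greater than $\dim K$, so it is trivial. In the second case the same connectivity lets us trivialize it so as to recover the parallelization up to homotopy.

We now have a formal immersion. Apply the Smale–Hirsch theorem to the strata $A_J$, beginning with the deepest. Away from the deeper strata the target is a Euclidean space. At each stage extend to the normal directions by the $\psi_j$, $j\in J$. ∎

For the rest of this section we assume the hypotheses of Theorem A.

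**Proposition 2.2:** *For every $\varepsilon>0$ there is an $\varepsilon$-small $X$ such that $\bar X$ is diffeomorphic to $W$ and $Z=\bar X\setminus X$ is a deformation retract of $\bar X$.*

**Proof:** Lemma 2.1 immerses a neighborhood of $K$ in $\bar N$, with $A_j=\{t_j=\infty\}$. A compact framed submanifold $D$ with boundary lies in the closed framed submanifold $\partial(D\times I)$, where $I$ is a short normal segment. We call this *closing up* $D$. Closing up a neighborhood of $K\cap B_i$ in $B_i$, we may assume that the $B_i$ lie in the domain of the immersion.

Perturb the immersion, keeping $A_j=\{t_j=\infty\}$, so that the $B_i$ are immersed with normal crossings transverse to the strata of $\bar N$. Choose the ends so that these submanifolds are products on them. Proposition 1.8 now gives $N'$.

Let $\bar X\subset\bar N'$ be a thin regular neighborhood of $K$. After expanding the tubes around the $A_j$, it is a product on the ends. By the $h$-cobordism theorem $\bar X\cong W$. Also $\bar X_J\simeq K\cap A_J$ and $Z\simeq K$.

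We build $N'$ from $X$ by filling in the strata, beginning with the deepest. At the stage $J$, the part of $\bar N'_J$ already present is the union of $\bar X_J$ and the tubes around the deeper strata. This union is simply connected, since its members are simply connected and all their intersections are nonempty and connected. It is a regular neighborhood of a polyhedron of codimension at least three, so its boundary and its complement are simply connected too.

Since $\bar N'_J$ is $2$-connected, the complement has no homology relative to its boundary in degrees at most two. By Smale's theorem it is obtained by attaching handles of index at least three. We attach the products of these handles with the ends belonging to $J$.

Read backwards, this obtains $X$ from $N'$ by removing tubular neighborhoods of finitely many cocores, one after another. Each cocore is neat, framed and of codimension at least three. So Lemma 1.6 applies. ∎

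We next pass from $X$ to a hypersurface far out on its ends. Let $s(t)$ be smooth and nondecreasing, equal to $1$ for $t\le-3$ and to $t+4$ for $t\ge-2$. Let $h$ be a homogeneous regularized minimum on $(0,\infty)^r$. Thus $h$ is smooth, concave, nondecreasing and homogeneous of degree one. It lies between $0.9\min$ and $\min$, and it ignores arguments larger than $1.1\min$. Put
$$\lambda=1+a\,h\big(s(t_1),\dots,s(t_r)\big),$$
where $a>0$ is small and depends only on $N$. Let $\kappa(t)$ be a cutoff, equal to $1$ for $t\le-3$ and to $0$ for $t\ge-2$. At points where $t_j\ge-3$ exactly for $j\in J$, replace the metric of $X$ by
$$\lambda^2g_{X_J}+\sum_{j\in J}\lambda^{2\kappa(t_j)}g_\Gamma .$$

Let $\beta$ be smooth, zero on $(-\infty,\frac34]$ and strictly convex beyond, with $\beta(1)=1$. For large $L$ define
$$Y=\Big\{\sum_j\beta(t_j/L)=1\Big\}\subset X .$$
From now on $g$ is the induced metric on $Y$, and $\hat g=\lambda^{-2}g$. Constants $C_n$ and $c_n$ depend only on $N$. Constants $C$ may depend on $X$ and on the other choices, but not on $L$.

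**Lemma 2.3:** *There is a fixed bump function $b_0\ge0$, supported near the center of the hypersurface $\sum\beta=1$ and positive there, such that $b=L^{-2}b_0(t/L)$ satisfies*
$$\mathrm{Ric}^5_f\ge(b-2V\lambda^{-2})\,g\quad\text{on }Y.$$
*Moreover*
$$\int_YV\lambda^{-2}\phi^2+\int_{\partial Y}V'\lambda^{-1}\phi^2\le C_n\varepsilon\int_Y(|\nabla\phi|^2+\lambda^{-2}\phi^2). \tag{2.4}$$

**Proof:** The warping creates the cross term $-2\,df\,d\log\lambda$, which is at least $-\frac1{20}df^2-20(d\log\lambda)^2$. The first part accounts for the passage from $Q=4$ to $Q=5$. The second part is at least $-V\lambda^{-2}g$, since $V\ge1$ wherever $df\ne0$.

Suppose that some $t_j\le-1$. Then $\lambda$ depends only on coordinates $t_i\le-0.7$, and it differs from $1$ by $O(a)$ in $C^2$. The remaining errors are absorbed by $c_0$.

Otherwise the metric is a warped product, with a fibre of dimension $d$ and a warping function that is concave in the $t_j$. This gives a nonnegative contribution in the $t$-directions. The errors in the fibre and in the spheres are $O(a)\lambda^{-2}$, and $c_0$ absorbs them.

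In both cases, passing to $Y$ replaces a flat factor by a convex hypersurface. Since $\lambda$ is concave and nondecreasing, it stays concave on this hypersurface. Near the center the second fundamental form is at least $c_n/L$, so $-\mathrm{Hess}\,\lambda/\lambda\ge c_nL^{-2}$ in the $t$-directions. This gives $b$.

Apply 1.2(c) to functions spread far along the ends. This gives the same inequality on each $X_J$. Now take a partition of unity whose cutoffs vary in $-3\le t_j\le-2$, and integrate these inequalities over the slices $X_J$. On each slice that occurs, $\lambda$ is either constant or close to $1$. This proves 2.4. ∎

We close the boundary of $Y$ by collapsing, at each boundary point, the spheres for which $t_j$ is largest.

**Lemma 2.5:** *By a change near $\partial Y$ we obtain a manifold with corners $Q$, with data $g,\lambda,f,t_j,V,\zeta$ and functions $0\le w_j\le1$, that has the following properties. Here $F=f-2\sum\log w_j$, and integrals have the weight $e^{-F}$.*

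1. *The faces are the sets $w_j=0$, and $w_j=1$ where $t_j\le L/2$. Collapsing the $j$-th sphere $S^q$ over the $j$-th face gives $\partial W$.*
2. *Near the $j$-th face, $\hat g$ is the product of $dw_j^2$ with the face, and the other data do not depend on $w_j$. Where $t_j\ge0$, the $j$-th sphere is a Riemannian factor of $g$ of radius one, on which no data depend.*
3. *We have $|dt_j|^2\le C_n(1+V)$ where $t_j\ge0$, and*
$$\mathrm{Ric}+\mathrm{Hess}F\ge\tfrac15df^2+2\sum(d\log w_j)^2+(b-V\lambda^{-2})g.$$
4. *$\int V\lambda^{-2}\phi^2\le C_n\varepsilon\int(|\nabla\phi|^2+\lambda^{-2}\phi^2)$.*
5. *Modulo these spheres, $\hat g$ has bounded geometry, uniformly in $L$. The functions $f,w_j,V$ and the forms $d\log\lambda$, $\lambda^{-1}dt_j$ are uniformly bounded with all derivatives.*

**Proof:** Let $y$ be the distance to $\partial X$ in the original metric of $X$. Let $m$ be a regularized maximum of the $t_j$ of width $\lambda/2$, so that $0\le m-\max t_j\le\lambda/2$. Let $\Phi$ be concave, with $\Phi(x)=x$ near $0$ and $\Phi(x)=1$ for $x\ge2$. Put
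$$x_j=\frac y\sigma-1+\frac{m-t_j}\lambda,\qquad Q=\{x_j\ge0\text{ for all }j\},\qquad w_j=\Phi(x_j).$$
The faces are transverse, uniformly in $L$, and all $w_j=1$ for $y\ge3\sigma$.

For small $\sigma$ we have $\mathrm{Hess}\,x_j\le2\sigma^{-1}V'\hat g$ wherever $x_j\le2$. So the inequality in (3) holds after we double $V$ and add $2V'\partial_y\log\Theta$, where $\Theta=\prod w_j^2$. On each normal line $\Theta$ increases from $0$ to $1$. Integration by parts and the Cauchy–Schwarz inequality give
$$\int^{3\sigma}\big(\Theta'+\sigma^{-1}\Theta\big)\phi^2\,dy\le C_n\Big(\phi(3\sigma)^2+\sigma\int^{3\sigma}\Theta\,\phi'^2\,dy\Big).$$
The region $\{y\ge3\sigma\}$ is almost isometric to $Y$. So 2.4 gives (4) for a small $\sigma$ that does not depend on $L$.

Now regard the $w_j$ as the radii of auxiliary $2$-spheres over $(Q,\hat g)$. Carry out the interpolation of Lemma 1.7 modulo the spheres $S^q$, interpolating $\log\lambda$ and the $t_j$ as well. We need no estimate on the auxiliary spheres. The gradients of the interpolated $t_j$ are bounded independently of the size of the neighborhood, so this bound can be added to $V$ there. The proof of Lemma 1.4 preserves (4). All choices are uniform in $L$, so we obtain (2)–(5).

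It remains to identify the collapsed manifold $M$. In the collar coordinate $D=\lambda(y/\sigma-1)+m$, the region $Q$ is given by $D\ge t_j$ for all $j$. Reparametrizing the collar lines, we may regard $D\in[0,2L]$ as a fixed collar coordinate of $\bar X$. Let $\xi_j\in\mathbb R^{q+1}$ be the normal coordinate at infinity, with $|\xi_j|=e^{-t_j}$.

Let $\Psi$ be nondecreasing, with $\Psi(x)=\sqrt x$ near $0$ and $\Psi(x)=1$ for $x\ge1$. Move each point of $Q$ radially to
$$|\xi_j|=e^{-t_j}\,\Psi(D-t_j).$$
This equation determines $t_j$ as a smooth function $T(|\xi_j|^2,D)$. It decreases in the first variable and is nondecreasing in the second, with $T(0,D)=D$. So $M$ is diffeomorphic to the boundary of the smooth domain
$$U=\Big\{\sum_j\beta\big(T(|\xi_j|^2,D)/L\big)\ge1\Big\}\subset\operatorname{int}\bar X .$$

Increasing $D$ and then decreasing the $|\xi_j|$ retracts $U$ onto a copy of $Z$. Hence $U\subset\bar X$ is a homotopy equivalence. Since $Z$ has codimension greater than two, $\partial U$ and $\bar X\setminus U$ are simply connected. The $h$-cobordism theorem gives $M\cong\partial W$. ∎

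**Lemma 2.6:** *If $\varepsilon$ is small in terms of $N$, then on $Q$*
$$\int\lambda^{-2}\phi^2\le C_n\int(|\nabla\phi|^2+b\,\phi^2).$$

**Proof:** First consider the hypersurface $Y$ built from the model $N$. Let $\beta_1$ be $1$ below $\frac12$ and $0$ above $\frac34$. The field $E=\lambda^{-1}\sum\beta_1(t_j/L)\,\partial/\partial t_j$ is tangent to $Y$, and
$$\mathrm{div}E\ge c_n\lambda^{-2}-C_nL^{-2}.$$
Where all $t_j\ge-2$, the positive term comes from the density $\lambda^d$. Elsewhere it comes from $qR'/R$. Hence
$$\int\lambda^{-2}\phi^2\le C_n\int(|\nabla\phi|^2+L^{-2}\phi^2).$$
Where $\min t_j$ is a small multiple of $L$, the last term is absorbed by the left side. After rescaling, the rest of $Y$ is a fixed connected domain times small round spheres. There the Poincaré inequality replaces $L^{-2}$ by $b$.

In general, apply this to $\zeta\phi$. By 1.2(b) the error is at most $C_n\int V\lambda^{-2}\phi^2$, and 2.5(4) absorbs it. ∎

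**Lemma 2.7:** *Let $0<\gamma<1$, let $\varepsilon$ be small in terms of $\gamma$ and $N$, and let $L$ be large. Then there is a function $u$ on $Q$ with*
$$-\Delta_Fu\ge(2V+c_n\gamma)\lambda^{-2}-b+\gamma^{-1}|du|^2,\qquad 0\le u\le C_n\gamma\log L+C .$$
*It is even in $w_j$ at the $j$-th face, and constant on the $j$-th sphere where $t_j\ge L^{1/4}$. Its derivatives with respect to $\hat g$ are bounded uniformly in $L$.*

**Proof:** Put $P=(2V/\gamma+2c_n)\lambda^{-2}$. By Lemmas 2.5 and 2.6 we can choose $c_n$ and then $\varepsilon$ so that
$$\int P\phi^2\le\tfrac12\int(|\nabla\phi|^2+b\phi^2).$$
Hence the equation $-\Delta_Fv+(b-P)v=b$ has a unique solution. After we adjoin the auxiliary $2$-spheres, this is a smooth elliptic equation on a closed manifold. So $v$ is smooth and even at the faces. The operator is positive and sends $v-1$ to $P\ge0$, so $v\ge1$.

The energy estimate bounds $\int\lambda^{-2}v^2$ by $C_n\int b\le CL^n$. Unit balls of $\hat g$ are uniformly equivalent to products of Euclidean balls with small round spheres, so the Harnack inequality holds uniformly. It follows that $v\le CL^{3n}$.

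On $\{t_j\ge0\}$, let $v_j$ be the average of $v$ over the $j$-th sphere. The difference $z=v-v_j$ solves the homogeneous equation and has mean zero on unit spheres. So for any cutoff $\psi$ that is constant on these spheres,
$$\int\psi^2z^2\le\int|\nabla(\psi z)|^2\le2\int|\nabla\psi|^2z^2 .$$
By iteration, $z$ decays exponentially with the $g$-distance from the edge of any such region. We use this twice.

First apply it on a unit ball of $\hat g$ where $\lambda$ is large. It shows that the non-invariant part of $v$ is $O(e^{-c\lambda})v$ on the half ball, with all derivatives. Schauder estimates for the invariant part then bound all derivatives of $\log v$.

Then apply it on all of $\{t_j\ge0\}$. It shows that for $t_j\ge L^{1/8}$, the function $z$ and its derivatives are smaller than any power of $L$. So we can pass from $v$ to $v_j$ across $L^{1/8}\le t_j\le2L^{1/8}$, for one $j$ after another. This costs less than $c_n\lambda^{-2}$ in $P$. Finally put $u=\gamma\log v$. ∎

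**Proof of Theorem A:** We choose in turn a small $\gamma$, then $\varepsilon$ and $X$, then a small $x_1$, a large $\Lambda$, and finally $L$.

*The conformal change.* Put $\tilde g=e^{2u}g$, $\tilde f=f+(n-2)u$ and $\tilde F=F+(n-2)u$. Then
$$\widetilde{\mathrm{Ric}}+\widetilde{\mathrm{Hess}}\,\tilde F=\mathrm{Ric}+\mathrm{Hess}F-(n-2)du^2-2\,du\,dF-(\Delta_Fu)\,g .$$
For $\gamma$ small in terms of $n$, Lemmas 2.5 and 2.7 and the Cauchy–Schwarz inequality give
$$\widetilde{\mathrm{Ric}}+\widetilde{\mathrm{Hess}}\,\tilde F\ge\tfrac1{10}d\tilde f^2+\sum(d\log w_j)^2+(V+c_n\gamma)\hat g+\tfrac1{2\gamma}|du|^2g. \tag{2.8}$$

*Absorbing the weight.* Let $\theta_j$ be a cutoff function of $\log t_j/\log L$, equal to $0$ for $t_j\le L^{1/4}$ and to $1$ for $t_j\ge L^{1/2}$. From similar cutoffs form a partition of unity $\chi_j$, with $\chi_j$ supported in $t_j\ge L^{1/2}$. This is possible because $\max t_j>L/2$. The $\hat g$-derivatives of these functions are $O(1/\log L)$. By 2.5(3) and the bound on $u$,
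$$\tilde f^{\,2}\,|d\chi_j|^2_{\hat g}\le\big(C_n\gamma^2+o(1)\big)(1+V)\qquad\text{as }L\to\infty .$$

Let $g'$ be the metric obtained from $\tilde g$ by multiplying the radius of the $j$-th sphere by $e^{\varphi_j}$, where
$$q\,\varphi_j=2\log w_j-\chi_j\tilde f-\Lambda\theta_j .$$
We have $-q\sum\varphi_j=\tilde F+\Lambda\sum\theta_j$. So by 1.1, orthogonally to the altered spheres,
$$\mathrm{Ric}(g')=\widetilde{\mathrm{Ric}}+\widetilde{\mathrm{Hess}}\Big(\tilde F+\Lambda\sum\theta_j\Big)-q\sum\big(d\varphi_j^2+2\,d\varphi_j\,du\big).$$
The last term is at most
$$qr\,du^2+\frac8q\sum\Big(4(d\log w_j)^2+\chi_j^2d\tilde f^2+\tilde f^2d\chi_j^2+\Lambda^2d\theta_j^2\Big).$$
Since $q=100$, for small $\gamma$ and large $L$ inequality 2.8 gives, in these directions,
$$\mathrm{Ric}(g')\ge\tfrac12\sum(d\log w_j)^2+\tfrac12c_n\gamma\,\hat g. \tag{2.9}$$

We measure the remaining curvatures in units of $(e^u\lambda)^{-2}$. Where $t_j\le L^{1/2}$, the function $\varphi_j$ is nonpositive and its derivatives tend to zero. So the $j$-th sphere keeps its positive curvature from 2.8. Where $t_j\ge L^{1/2}$, its curvature is at least
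$$\big((q-1)e^{-2y_j}-C\big)\,w_j^{-2},\qquad\text{where } y_j=\varphi_j-\log(\lambda w_j).$$
Since $\tilde f\ge-C$, a large $\Lambda$ makes $y_j\le-1$ and this curvature at least $1$ wherever $w_j\ge x_1$.

*The faces.* Let $G$ be smooth and concave, with $G(y)=y$ for $y\le-1$ and $G(y)=0$ for $y\ge1$. Where $w_j<x_1$, replace the radius $e^u\lambda w_je^{y_j}$ of the $j$-th sphere by
$$e^u\lambda w_j\,e^{G(y_j)} .$$
Near the face this equals $e^u\lambda w_j$. So by 2.5(2) we obtain a smooth metric $g''$ on $\partial W$. It differs from $g'$ only on the *cores* $\{w_j<x_1,\ y_j>-1\}$.

Write $x=w_j$ and $\vartheta=1-2/q$. On a fixed collar of the face, $y_j+\vartheta\log x$ is even in $x$ and has bounded derivatives. Put
$$\alpha=1-\vartheta G'\in[2/q,1],\qquad S=\alpha\vartheta G'-\vartheta^2G''\ge c\,(G'+|G''|).$$
Up to bounded terms, formula 1.1 gives the following contributions:

- $qS/x^2$ in the $x$-direction;
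- $O\big((G'+|G''|)/x\big)$ in the entries mixing $x$ with the other directions;
- $\big((q-1)(e^{-2G}-\alpha^2)+S\big)/x^2\ge S/x^2$ on the $j$-th sphere.

The contributions of different faces add, and their interactions are bounded because the data are even. Hence $\mathrm{Ric}(g'')\ge-C_2$ on the cores, where $C_2$ does not depend on $x_1$ or $\Lambda$ once $L$ is large.

Outside the cores $S$ is a positive constant. So for small $x_1$ the $j$-th sphere is also positively curved where $w_j\le x_1$. Thus 2.9 holds in all directions outside the cores.

It remains to gain $C_2$ on the cores. Choose a smooth $k$ with $k(s)=s$ for $s\le1$, and with $s^2k(s)$ nondecreasing and constant for $s\ge2$. Define $\psi$ by $\psi'(x)=x_1k(x/x_1)$, cut off at the fixed width of the collar, with $\psi=0$ beyond it. As $x_1\to0$, both $\psi$ and $\psi'$ tend uniformly to zero. Since $q\alpha\ge2$,
$$\Delta\psi=\psi''+q\alpha\,\psi'/x+o(1)\ge3\cdot1_{x\le x_1}-o(1),$$
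$$\mathrm{Hess}\,\psi\ge-C(x_1/x)^3\,1_{x\ge x_1}\,dx^2-o(1).$$

Multiply $g''$ by $\exp\big(-2C_2\sum\psi(w_j)\big)$. This adds
$$C_2\sum_j\big((n-2)\mathrm{Hess}\,\psi(w_j)+\Delta\psi(w_j)\,g''\big)+o(1)$$
to the Ricci tensor. The negative part of the Hessian is $o(1)\,dx^2/x^2$. It is supported outside the corresponding core, where a fixed positive multiple of $dx^2/x^2$ is available. On each core we gain $3C_2-o(1)$. So for small $x_1$ the Ricci curvature is positive everywhere. ∎

## 3. Plumbing Structures on Parallelizable Handlebodies

Let $W$ be as in Theorem B, and put
$$k=\lfloor\delta n/2\rfloor,\qquad b=\lfloor\delta n/8\rfloor,\qquad c=107 .$$
Group the handles into *bands*, in each of which the indices differ by at most $b$. This gives a filtration $\emptyset=W_0\subset W_1\subset\dots\subset W$ whose length is bounded in terms of $\delta$. The manifolds $W_i$, $i\ge1$, are simply connected. We shall cover each band by a bounded number of submanifolds. Throughout, $n$ is large in terms of $\delta$.

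**Lemma 3.1:** *After an isotopy of the attaching maps, there is a compact framed submanifold $H$ of codimension $k$ in $W_{i+1}\setminus\operatorname{int}W_i$, transverse to $\partial W_i$. It contains a polyhedron $P$ of dimension at most $(1-\delta)n$ such that $W_i\cup P$ is a deformation retract of $W_{i+1}$.*

**Proof:** We arrange inductively that each handle of the band has the form $D^j\times D^{n+1-k-j}\times D^k$, and that its attaching map respects the last factor wherever it meets the earlier handles of the band. Then $H$ is the union of the zero sections of the last factor, and $P$ is the union of the extended cores.

Let $S$ be the attaching sphere of the next handle. Treat the earlier handles of the band from last to first. The sphere $S$ meets a belt sphere $S^{n-j}$ in a manifold of dimension less than $b$. Near the attaching regions of the handles already treated, this manifold lies in the subsphere $S^{n-k-j}$.

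This subsphere has dimension at least $2b+2$, and those attaching regions meet it in a neighborhood of a complex of dimension less than $b$. So their complements in the sphere and in the subsphere are both $b$-connected. By general position, an isotopy relative to the boundary moves the intersection into the subsphere. Shrinking the handle toward its cocore then makes $S$ a product with $D^j$ over it.

At the end, the part of $S$ that runs over the band lies in $H$, and it has the homotopy type of a complex of dimension less than $b$. The normal $k$-frame of $H$ along this part extends to a normal frame of the new core, because the relevant Stiefel manifold is $b$-connected. We use this frame for the last factor of the new handle. ∎

**Lemma 3.2:** *Let $H$ be a compact manifold, let $\pi:H\to\mathbb R^m$ be an immersion with at most $w$ points in each fibre, and let $x:H\to\mathbb R^p$ be continuous. Let $\mathcal R\subset H\times H$ be a compact set of pairs on which $\pi$ agrees and $x$ differs. Then $H$ is covered by at most $w^2(pw^2+1)$ compact sets, none of which contains a pair from $\mathcal R$.*

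**Proof:** Choose $pw^2+1$ linear functionals on $\mathbb R^p$ in general position. For each fibre of $\pi$, one of them, $\ell$, has the property that $\ell\circ x$ separates every pair of $\mathcal R$ in that fibre.

Let $\Sigma_\mu$ be the set of points with exactly $\mu$ preimages. The map $\pi$ is a covering over $\Sigma_\mu$, and $\bigcup_{\mu'\ge\mu}\Sigma_{\mu'}$ is compact. Suppose that the interiors of the sets already chosen cover everything over the $\Sigma_{\mu'}$ with $\mu'>\mu$. What remains over $\Sigma_\mu$ then lies over a compact set. Cover that set by compact sets $T_\ell$, one for each functional, over which $\ell\circ x$ separates the pairs.

For each $i\le\mu$, take the points over $T_\ell$ at which $\ell\circ x$ has the $i$-th smallest value in its fibre, counted with multiplicity. This set is compact and contains no pair from $\mathcal R$. Since $\mathcal R$ is compact, the same is true of a compact neighborhood of it. Descending induction on $\mu$ finishes the proof. ∎

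We also need the directed embedding theorem [EM, §4.4]. Given an embedded manifold and a polyhedron of positive codimension in it, any homotopy of the tangent planes is approximated by a $C^0$-small isotopy near a slightly perturbed copy of the polyhedron. The theorem also holds in relative form.

**Lemma 3.3:** *The manifold $W$ has a spine of dimension at most $(1-\delta)n+1$ that lies in the union of an arrangement of codimension $c$. The number of members of the arrangement is bounded in terms of $\delta$ alone.*

**Proof:** We prove this for each $W_i$. For $W_1$, thicken the manifold $H$ of Lemma 3.1 to codimension $c$ and close it up.

Suppose that $W_i$ has a spine $K$ covered by $s$ submanifolds. By Lemma 2.1(2) and the Smale–Hirsch theorem there is an immersion
$$(x,\pi):W\to(\mathbb R^c)^s\times\mathbb R^{n+1-cs}$$
such that $K\subset\bigcup\{x_j=0\}$. Fix a small $\epsilon_0$ such that, in the induced flat metric, this immersion is injective on balls of radius $10\epsilon_0$. By the *plaque* of a point we mean the disc of radius $\epsilon_0$ through it in the $x$-directions.

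Take a regular neighborhood $X$ of $K$ that is a product near the sets $x_j=0$. For $\epsilon\ll\epsilon_0$ put
$$Z=X\cap\bigcup_j\{x_j=0\},\qquad U=X\cap\{\min_j|x_j|\le\epsilon\}.$$
Then $U$ is again a regular neighborhood of $K$, so we may take $W_i=U$. Contracting the small $x_j$ radially exhibits $U$ as a mapping cylinder over $Z$. Each ray of this cylinder lies in the plaque of any of its points.

Let $H\supset P$ be given by Lemma 3.1. We claim that $\pi$ can be made an immersion on $H$ near $P$. Let $\mathcal E$ be the trivial bundle of $x$-directions. Along $P\cap\partial U$, choose a vector field transverse to $\partial U$ and not contained in $\mathcal E$. Project $\mathcal E$ into $T\partial U$ along this field.

The Stiefel manifolds of $cs$-frames are more highly connected than the dimension of $P$. So the projected frame is homotopic to a part of the normal frame of $H\cap\partial U$. The directed embedding theorem in $\partial U$ then makes $H\cap\partial U$ nearly orthogonal to the projected frame. Let $H$ leave $\partial U$ along the chosen field, and repeat the argument in the interior, relative to the boundary. After we shrink $H$ around $P$, the map $\pi|_H$ is an immersion with trivial normal bundle of rank $k-cs$. This proves the claim.

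By general position this immersion has normal crossings. Its fibres have at most $w=\lceil 3/\delta\rceil$ points. The plaques of the points of $H$ form an immersed manifold with normal crossings. It has the same normal bundle, and it is transverse to the sets $x_j=0$.

Let $Z'\subset Z$ consist of $K$, the endpoints of the rays that start from $P\cap\partial U$, and the trail of these endpoints under a collapse of $Z$ to $K$. The union of $Z'$, these rays and $P$ is a deformation retract of $U\cup P$. So it is a spine of $W_{i+1}$, and it has the required dimension. It lies in the union of $Z$ and the plaques of the points of $H$.

Let $\mathcal R$ be the set of pairs of distinct points of $H$ whose plaques meet. It is compact. On its pairs $\pi$ agrees, and $x$ differs by the choice of $\epsilon_0$. Lemma 3.2 covers $H$ by $s'$ compact sets, where $s'$ is bounded in terms of $s$ and $\delta$. Over a neighborhood of each of these sets, the plaques form an embedded manifold.

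Since $n$ is large, $cs'\le k-cs$. So we can assign to each of the $s'$ sets its own block of $c$ vectors from the normal frame. Thicken each embedded manifold along all the normal vectors outside its block. The resulting submanifolds have codimension $c$, and they are in general position along the plaques. Indeed, on one branch they use different blocks, and different branches cross normally. They are also transverse to the sets $x_j=0$.

Close up these submanifolds and the sets $X\cap\{x_j=0\}$, putting the added parts in general position. This gives an arrangement with $s+s'$ members. ∎

**Lemma 3.4:** *The manifold $W$ satisfies the hypotheses of Theorem A.*

**Proof:** Thicken each submanifold from Lemma 3.3 along $6$ of its normal vectors, and separately along the other $101$. Closing up, we obtain an arrangement $A_1,\dots,A_r,B_1,\dots,B_r$ that satisfies (1). We may assume that $r\ge2$. Since $r$ is bounded, (3) holds. Moreover, discs of dimension at most five in any intersection of members can be made to miss the spine $K$ and all deeper intersections. It remains to achieve (2).

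First we make the inclusion into $W$ of every intersection of members $5$-connected. Treat the members in order. For each one, perform ambient surgeries along discs of dimension at most five in the intersections of the earlier members, beginning with the deepest. These surgeries take place far below the middle dimension and away from $K$.

It follows that the inclusions of the spaces $\Omega_J=A_J\cap\bigcup B_i$ into $W$ are also $5$-connected. We now enlarge $K$ by cells of dimension at most four. Each cell is placed in general position in some $\Omega_J$, so (1) and (3) persist. Write $K_J=K\cap A_J$.

For the nonempty sets $J$ with $1\notin J$, in decreasing order, add cells of dimension at most two in $\Omega_J$. Do this so that $K_J$ becomes nonempty, connected and simply connected.

Next deform the $3$-skeleton of $K\cap\bigcup_{j>1}A_j$ into $A_1$. We keep fixed what already lies in $A_1$, and we preserve each $\Omega_J$. Add the embedded trace of this deformation to $K$. This changes neither the homotopy type of $K$ nor that of any $K_J$ with $1\notin J$. It makes the pairs $(K,K_{\{1\}})$ and $(K_J,K_{J\cup\{1\}})$ $3$-connected. So every $K_J$ with $J\ne\emptyset,\{1\}$ is now simply connected.

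Up to homotopy, $K$ is the original spine with cells of dimension at most two attached. Kill its fundamental group by $2$-cells. Then the only nonzero homology group of $(W,K)$ is $H_3$, and it is free. Attach $3$-cells along a basis, so that $K$ is a spine again.

All these attaching maps can be deformed into $K_{\{1\}}$, and the cells can be placed in $\Omega_{\{1\}}$. This leaves the other $K_J$ with $J\neq\emptyset$ unchanged. The pair $(K,K_{\{1\}})$ remains $3$-connected, so $K_{\{1\}}$ is simply connected as well. ∎

Theorem B follows from Lemma 3.4 and Theorem A.

**Proof of Corollary C:** We may assume that $\delta\le\frac13$ and $n>126$. The Kervaire invariant vanishes in these dimensions [HHR]. So by [KM], $M\#\Sigma$ bounds a parallelizable manifold $W$ for some homotopy sphere $\Sigma$. If $M$ itself bounds one, we take $\Sigma=S^n$.

By framed surgery we make $W$ $(\lfloor n/2\rfloor-1)$-connected. Then $H_i(W,\partial W)=0$ for $i\le\delta n+1$, and hence $H^j(W)=0$ for $j\ge(1-\delta)n$. By Smale's theorem $W$ is built from handles of index at most $(1-\delta)n$. So Theorem B applies. ∎

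We close with the limits of the method. The homotopy sphere in Corollary C cannot be omitted, since some homotopy spheres have no metric of positive scalar curvature [Hi]. Our argument says nothing about the other homotopy spheres that bound no parallelizable manifold, because Lemma 2.1 needs the parallelization. Nor does it reach a fixed codimension. The number of submanifolds in Lemma 3.3 grows exponentially with the number of bands, and it must stay small compared with $\delta n$. Finally, the metrics cannot in general be chosen Sasakian. The dimension may be even, and a Betti number of odd degree below the middle dimension may be odd.
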